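# Lax pairs for Baxter equations and the ODE/IM correspondence for excited states of quantum $\mathfrak{sl}_n$ KdV

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin and Frenkel conjectured that each state of the quantum KdV theory of a simple Lie algebra is described by a differential operator with finitely many monodromy-free singular points. We prove this for $\mathfrak{sl}_n$, $n\ge3$, at every level, for generic momentum and generic central charge below $-2$. First we show that any Baxter equation of order $n$ is one half of a Lax pair, whose other half is an ODE with $n-1$ governing functions. For the eigenvalues of the quantum transfer matrices, analyticity in the momentum forces these functions to be rational. A rational gauge transformation then gives the conjectured operator. It is unique, and the number of its singular points equals the level of the state.

## 1 Introduction

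Quantum KdV theory, in the form given by Bazhanov, Lukyanov and Zamolodchikov [1], is a commuting family of transfer matrices and $Q$-operators acting in Virasoro modules. Its $\mathfrak{sl}_n$ version [2, 3] acts in Fock modules of the algebra $W_n$, and the case $n=3$ is the quantum Boussinesq theory. The parameters are a momentum $p=(p_1,\dots,p_n)$ with $\sum p_i=0$ and a coupling $\kappa$, which fixes the central charge
$$c=(n-1)\left(1-n(n+1)\frac{(1-\kappa)^2}{\kappa}\right).\tag{1.1}$$
The operators are given by convergent integrals for $0<\kappa<1-1/n$, that is for $c<-2$.

Dorey and Tateo [4] discovered that their vacuum eigenvalues are spectral data of an ODE. After the extensions in [5, 6, 2], this equation is
$$P(D)\psi=(z+\lambda z^{\kappa})\psi,\qquad D=-z\frac{d}{dz},\qquad P(s)=\prod_{i=1}^n(s-p_i).\tag{1.2}$$
For excited states, additional singular points were proposed in [7] for $n=2$, and by Feigin and Frenkel [8] in general. In scalar form the equation becomes
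$$\Big(D^n+\sum_{a=2}^nV_a(z)D^{n-a}\Big)\psi=(z+\lambda z^\kappa)\psi.\tag{1.3}$$
We call (1.3) an *oper with momentum $p$* if the $V_a$ are rational and regular at $0$ and $\infty$, the operator on the left equals $P(D)$ at $z=0$, and all solutions are meromorphic at the poles of the $V_a$ for every $\lambda$.

The exponents $e_1,\dots,e_n$ at such a pole are distinct integers with sum $n(n-1)/2$. Define its *multiplicity* as
$$d=\frac1{2n}\Big(\sum_{i=1}^n e_i^2-\sum_{i=0}^{n-1}i^2\Big).\tag{1.4}$$
This is the normalized Casimir value of a nonzero dominant element of the root lattice. Every such element dominates the highest root. Hence $d\ge1$, with equality exactly for the exponents $-1,1,2,\dots,n-2,n$, in which case we call the singular point *simple*. Opers with simple singular points are the quantum KdV opers of [8, 10].

For $\kappa<1-1/n$ an oper has a unique solution asymptotic to $z^{(1-n)/2n}\exp(-nz^{1/n})$ as $z\to+\infty$, and this solution is entire in $\lambda$ [10]. Expand it in the Frobenius solutions $z^{-p_i}(1+\dots)$, which are series in $z$ and $\lambda z^\kappa$. The coefficients, divided by their values at $\lambda=0$, are the *$Q$-functions* $Q_i(\lambda)$ of the oper. The Feigin–Frenkel conjecture, as formulated by Masoero and Raimondo [10, Conjecture 0.1], says that to each state there corresponds a unique quantum KdV oper whose $Q$-functions are the eigenvalues of the $Q$-operators.

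Both sides are known to satisfy the same functional relations [9, 10], but these relations alone do not identify them. For $n=2$, Conti and Masoero [11] studied the opers and the Bethe equations at large momentum and obtained the correspondence up to gaps which they point out. Masoero and Ruzza [12] treated the free-fermion point $n=2$, $c=-2$. For excited states with $n\ge3$ we know only of checks at low levels.

Here we prove the conjecture for all $n\ge3$ and all levels $N$, for generic $p$ and for irrational $\kappa\in(0,1-1/n)$ outside a finite set depending on $N$. We also prove that the oper has exactly $N$ singular points. We do not prove the converse, that every oper comes from a state.

A similar idea appears in the work of Rumanov [13]. He required a solution of a Fokker–Planck equation of quantum origin to be a component of an eigenvector of a classical Lax pair. This can be arranged in great generality, at the price of finding certain governing functions. Classical integrability appears when these functions have finitely many poles, which in his case move as Calogero particles. He suggested a link with the ODE/IM correspondence in [14]. We attach a Lax pair to Baxter's equation, and we derive the finite pole structure instead of taking it as an ansatz.

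Several other ingredients have precedents. Analyticity in the momentum was used for the vacuum in [5]. Reconstruction of an ODE from $Q$-functions, by a different method, was proposed in [15]. The condensation of singular points at large momentum was found for $n=2$ in [11]. The duality $\kappa\leftrightarrow1/\kappa$ is discussed in [1, 9].

Section 2 attaches a Lax pair to a general Baxter equation. Section 3 determines the governing functions for quantum $\mathfrak{sl}_n$ KdV. Section 4 converts them into opers and contains the main result, Theorem 3. Section 5 lists what remains open. The estimates and longer computations are in the appendices. Throughout, $n\ge3$.

## 2 Baxter equations and Lax pairs

In this section $\kappa$ is any positive irrational number. Functions of $\lambda$ are formal power series, and a superscript $(m)$ denotes the coefficient of $\lambda^m$. Put $\omega=e^{2\pi\mathrm i\kappa}$, $x_i=e^{2\pi\mathrm ip_i}$ and $p_{il}=p_i-p_l$. Call $p$ *nonresonant* if $p_{il}\notin\mathbb Z+\kappa\mathbb Z$ for $i\ne l$.

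Consider a general Baxter equation
$$\sum_{a=0}^n(-1)^aT_a(\lambda)\,x_i^{-a}\,Q_i(\omega^{-a}\lambda)=0,\qquad Q_i(0)=1,\tag{2.1}$$
where $T_0=T_n=1$ and $T_a(0)$ is the $a$-th elementary symmetric function of the $x_i$. At order $\lambda^m$ the coefficient $Q_i^{(m)}$ appears with the factor $\prod_l(1-x_lx_i^{-1}\omega^{-m})$. So for nonresonant $p$ the $T_a$ determine the $Q_i$. The $Q_i$ also determine the $T_a$, since the $x_i$ are distinct.

We want the $Q_i$ to be the components, in a Frobenius basis, of an eigenvector of the Lax pair
$$L\chi=z\chi,\qquad \sum_{a=0}^n(-1)^aT_a(\lambda)\mathcal M^a\chi=0,\tag{2.2}$$
where $(\mathcal M\chi)(z,\lambda)=\chi(e^{2\pi\mathrm i}z,\omega^{-1}\lambda)$. The variable $\zeta=\lambda z^\kappa$ is fixed by $\mathcal M$ and satisfies $D\zeta=-\kappa\zeta$. Thus $\mathcal M$ commutes with every operator
$$L=D^n+\sum_{a=2}^nW_a(\zeta)D^{n-a}=P(D)+\sum_{m\ge1}\zeta^mw_m(D),\qquad \deg w_m\le n-2.\tag{2.3}$$
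The series $W_a$ are our governing functions. We compute $T_a$ and $Q_i$ for a given $L$, and then invert the result.

Put $k=z^{1/n}$. The equation $L\chi=z\chi$ has a unique formal solution
$$\hat\chi=k^{(1-n)/2}e^{-nk}\sum_{r\ge0}\xi_r(\zeta)k^{-r},\qquad \xi_0=1.\tag{2.4}$$
Indeed, substitution expresses $(nD+r)\xi_r$ linearly through $\xi_0,\dots,\xi_{r-1}$ and their derivatives, with coefficients affine in the $W_a$. The operator $nD+r$ is invertible on power series in $\zeta$. The same recursion expresses $W_a$ as a differential polynomial in $\xi_1,\dots,\xi_{a-1}$. Its first step says that $W_2+(nD+1)\xi_1$ is a number depending only on $n$. We define $\tau=1+O(\zeta)$ by
$$\xi_1=\xi_1(0)-D\log\tau,\qquad W_2=W_2(0)+D(nD+1)\log\tau.\tag{2.5}$$

To any finite order in $\lambda$, the functions $z^{-m\kappa}\chi^{(m)}$ satisfy a linear system with rational coefficients. Its exponential factors at infinity are $e^{-n\epsilon k}$, $\epsilon^n=1$. By the Borel summability of formal solutions of such systems [16], there is a unique solution $\chi$ asymptotic to $\hat\chi$, coefficientwise in $\lambda$, for $|\arg z|<(n+1)\pi$. On the positive ray its remainder solves a Volterra equation, so $\chi$ is holomorphic in the parameters.

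The Wronskian of $\chi,\mathcal M\chi,\dots,\mathcal M^{n-1}\chi$ with respect to $D$ is independent of $z$. For $m\geq1$ its $\lambda^m$ coefficient has an expansion in the powers $z^{m\kappa-r/n}$, none of which is constant. So the Wronskian is a nonzero number independent of $\lambda$ and $L$. Consequently $\chi$ satisfies the second equation of (2.2) for unique $T_a$ with $T_0=T_n=1$. These are its Stokes multipliers. Each $T_a^{(m)}$ is entire in $p$ and the $w_l$. It is also homogeneous of weight $m$ when $w_l$ has weight $l$, and hence polynomial in the $w_l$.

For nonresonant $p$ there are Frobenius solutions $\psi_i=z^{-p_i}\sum_{j,m\ge0}c_{jm}z^j\zeta^m$, with $c_{00}=1$ and
$$P(p_i-j-m\kappa)\,c_{jm}=c_{j-1,m}-\sum_{l=1}^mw_l\big(p_i-j-(m-l)\kappa\big)c_{j,m-l}.\tag{2.6}$$
Write $\chi=\sum_iC_iQ_i(\lambda)\psi_i$ with $Q_i(0)=1$. Since $\mathcal M\psi_i=x_i^{-1}\psi_i$, these $Q_i$ satisfy (2.1).

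To compute them, take the Mellin transform $\int_0^\infty\chi z^{s-1}dz=\mathrm{const}\cdot g(s)\prod_l\Gamma(s-p_l)$, where $g=1+O(\lambda)$. Then $Q_i=g(p_i)$, and
$$g(s+1)-g(s)=\sum_{m\ge1}\lambda^mw_m(s+m\kappa)\gamma_m(s)\,g(s+m\kappa),\qquad \gamma_m(s)=\prod_l\frac{\Gamma(s-p_l+m\kappa)}{\Gamma(s-p_l+1)}.\tag{2.7}$$
By (2.4), $g^{(m)}(s)$ has an expansion in the non-integer powers $s^{nm\kappa-r}$ as $s\to+\infty$. This fixes the solution of (2.7). Let $\sum'$ denote the constant term in the asymptotic expansion of the partial sums. We get
$$Q_i^{(m)}=-{\sum_{\sigma\ge0}}'\,w_m(p_i+\sigma+m\kappa)\,\gamma_m(p_i+\sigma)+(\text{a polynomial in }w_1,\dots,w_{m-1}).\tag{2.8}$$
Put $M_{ib}=\sum'_\sigma(p_i+\sigma)^b\gamma_m(p_i+\sigma)$ for $0\le b\le n-2$, and $M_{i,n-1}=1$. Appendix A shows that, up to a nonzero constant,
$$\det M=\prod_{i<l}p_{il}\ \prod_{i\ne l}\frac{\Gamma(p_{il}+m\kappa)}{\Gamma(p_{il}+1)}.\tag{2.9}$$

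Now let $B(X)=\sum_a(-X)^aT_a$, so that $B^{(0)}(X)=\prod_l(1-x_lX)$. By (2.1), a variation of $w_m$ gives
$$\delta B^{(m)}(x_i^{-1})=-B^{(0)}(x_i^{-1}\omega^{-m})\,\delta Q_i^{(m)}.$$
The polynomial $\delta B^{(m)}$ has no terms of degree $0$ or $n$. The last column of $M$ corresponds in this formula to $B^{(0)}(X)-B^{(0)}(\omega^{-m}X)$, which has no constant term and has leading coefficient $\pm(1-\omega^{-nm})\neq0$. Multiply (2.9) by $\prod_iB^{(0)}(x_i^{-1}\omega^{-m})$, divide by the Vandermonde determinant of the $x_i^{-1}$, and use the reflection formula. Up to a nonzero constant,
$$\det\frac{\partial(T_1^{(m)},\dots,T_{n-1}^{(m)})}{\partial w_m}=\prod_{i\ne l}\frac1{\Gamma(1-m\kappa-p_{il})}.\tag{2.10}$$
This vanishes only on the hyperplanes
$$H_{il}^{jm}:\quad p_{il}=j-m\kappa,\qquad j,m\ge1.\tag{2.11}$$
Solving for $w_1,w_2,\dots$ in turn gives our first result.

**Theorem 1.** *For $p$ outside the hyperplanes (2.11), every Baxter equation (2.1) belongs to a unique Lax pair (2.2), (2.3) with eigenvector asymptotic to (2.4). Each $w_m$ is a polynomial in the $T_a^{(l)}$, $l\le m$. Its coefficients are meromorphic in $p$ and have poles only on these hyperplanes.*

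### 2.1 Resonances

We next describe $L$ near a *general* point of $H_{il}^{jm}$, meaning a point where no difference other than $\pm p_{il}$ lies in $\mathbb Z+\kappa\mathbb Z$.

Write $\psi_l=\sum_{a\ge0}\varphi_a$ with $\varphi_a=z^{a-p_l}r_a(\zeta)$. Then $L\varphi_0=0$ and $L\varphi_a=z\varphi_{a-1}$. With $f=D\log\varphi_0$ we can factor $L=L_1(D-f)$. The Darboux transformation $\psi\mapsto k^{-1}(D-f)\psi$ intertwines $z^{-1}L$ with $z^{-1}\tilde L$, where
$$\tilde L=zk^{-1}(D-f)z^{-1}L_1k.\tag{2.12}$$
This operator is again of the form (2.3). Its momentum is obtained by adding $1/n$ to every $p_b$ and subtracting $1$ from $p_l$. The transformation preserves the normalization (2.4) and multiplies $T_a$ by $e^{2\pi\mathrm ia/n}$.

By the uniqueness in Theorem 1, $L$ is therefore obtained by $j$ such steps from an operator $L'$ whose momentum is near the hyperplane $p'_{il}=-m\kappa$. There (2.10) does not vanish, so $L'$ is regular as a function of $p$ and the $T_a$.

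From now on let $\varphi_a$ refer to $L'$. Each step annihilates the first member of this chain and maps the rest to the chain of the next operator. The composite is $k^{-j}(D^j+\dots)$ and annihilates $\varphi_0,\dots,\varphi_{j-1}$. As in Crum's theorem [17], it follows that
$$\chi=k^{-j}\frac{\operatorname{Wr}(\varphi_0,\dots,\varphi_{j-1},\chi')}{\operatorname{Wr}(\varphi_0,\dots,\varphi_{j-1})},\qquad \tau=\tau'\,\frac{\operatorname{Wr}(\varphi_0,\dots,\varphi_{j-1})}{\operatorname{Wr}(\varphi_0,\dots,\varphi_{j-1})|_{\zeta=0}},\tag{2.13}$$
where $\chi'$ and $\tau'$ belong to $L'$.

Only one denominator in (2.6) vanishes on the hyperplane, namely that of $\rho=c_{0m}$. So each $r_a$ is a regular series plus $\rho\zeta^m$ times another regular series, and $\rho$ has at most a simple pole. This has two consequences. First,
$$\text{all Taylor coefficients of all }\tau\xi_r\text{ have poles of order at most }j\text{ on }H^{jm}_{il}.\tag{2.14}$$
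Second,
$$\tau=\sum_{b=0}^j(\rho\zeta^m)^b\,\tau_b(\zeta),\qquad \tau_b\text{ regular}.\tag{2.15}$$
Evaluating the Vandermonde determinants, we find that on the hyperplane the polynomial $\mathcal R(u)=\sum_b\tau_b(0)u^b$ is
$$\mathcal R(u)=\sum_{S\subset\{0,\dots,j-1\}}u^{|S|}\prod_{a\in S}\beta_a\prod_{a\in S,\,a'\notin S}\frac{a-a'+\nu}{a-a'},\qquad \beta_a=\prod_{r=1}^a\left(\frac{r-\nu}{r+\nu}\prod_{b\ne i,l}\frac{p'_{lb}-r}{p'_{lb}-r-\nu}\right),\tag{2.16}$$
where $\nu=m\kappa$. It has degree $j$ and constant term $1$.

For all but finitely many $\nu$, the discriminant of $\mathcal R$ is not identically zero on the hyperplane. To see this, let all $p'_{lb}\to\infty$ for $b\neq i,l$, and then let $\nu\to\infty$. The term with $|S|=b$ is asymptotic to
$$\nu^{b(j-b)}(-1)^{\sum_Sa}\Big/\prod_{a\in S,\,a'\notin S}(a-a').$$
The denominator has $\sum_S(j-1-a)-b(b-1)/2$ negative factors, so the sign depends only on $b$. The coefficient of $u^b$ thus has exact order $\nu^{b(j-b)}$. This exponent is strictly concave in $b$, so the $j$ roots have different orders of magnitude.

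### 2.2 The dual form of the Lax pair

Call $L$ *monodromy-free* if the $W_a$ are rational and, for all $\zeta_0\ne0$ and $\mu\in\mathbb C$, the equation
$$L\psi=\mu(\zeta/\zeta_0)^{1/\kappa}\psi\tag{2.17}$$
has $n$ independent Laurent series solutions at $\zeta_0$. Call it *finite* if in addition $L+\zeta$ is regular at $\zeta=\infty$. Comparison with (1.3) shows that an oper is the same thing as a finite operator for the dual data
$$(\kappa,\ p,\ D,\ z,\ \zeta)\longmapsto(1/\kappa,\ p/\kappa,\ D/\kappa,\ \kappa^{-n}\zeta,\ \kappa^{-n}z).\tag{2.18}$$
We now move the poles of a finite operator from the $\zeta$-line to the $z$-line.

At each pole $\zeta_0$, equation (2.17) has a Frobenius basis with coefficients polynomial in $\mu$. Form its Wronski matrix $\Psi$ and substitute $\mu=z(\zeta/\zeta_0)^{-1/\kappa}$. The entries become Laurent series in $\zeta-\zeta_0$ over $\mathbb C[z]$, and $\det\Psi$ is a nonzero number.

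Let $\mathcal E$ consist of the operators $\sum_{r<n}a_rD^r$ with $a_r\in\mathbb C(z)(\zeta)$ such that the $a_r$ are regular at finite $\zeta$ away from the poles of $L$, and $(a_0,\dots,a_{n-1})\Psi$ is regular at each pole. It is a free $\mathbb C(z)[\zeta]$-module of rank $n$. Since $\det\Psi$ is constant, the determinant of any basis is independent of $\zeta$. Composition with $D$, reduced by $L\psi=z\psi$, preserves $\mathcal E$.

Give an element the degree $\max_r(n\deg_\zeta a_r+r)$. Finiteness of $L$ implies that $D$ raises the degree by exactly one and keeps the leading coefficient. Let $\Phi$ have the minimal degree $d_0$. Then $\Phi,\dots,D^{n-1}\Phi$ is a basis, and its determinant has degree $d_0$ in $\zeta$. So $d_0=0$, and we can normalize
$$\Phi=\sum_{r<n}a_rD^r,\qquad a_r=\delta_{r0}+O(1/\zeta).$$
The determinant is then $1$. The element $D^n\Phi-\zeta\Phi$ has degree less than $n$, so it is a combination of $\Phi,\dots,D^{n-1}\Phi$ over $\mathbb C(z)$. Thus $\Phi\psi$ solves an equation (1.3) with rational $V_a$. There is no term in $D^{n-1}$ because Wronskians are preserved. The solutions $\Phi\psi$ are meromorphic at every $z\ne0$.

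*The point $z=0$.* The construction can be repeated over $\mathbb C$ with $z=0$, and the minimal degree is again $0$. If $\Phi$ had a pole at $z=0$, its leading coefficient there would be a nonzero element of negative degree. Hence $\Phi$ and the $V_a$ are regular at $z=0$. At $z=\zeta=0$ the gauge matrix conjugates the two companion matrices, so the momentum is $p$.

*The point $z=\infty$.* Apply $\Phi$ to the $n$ branches of $\hat\chi$. Their Wronskian is unchanged, so $\Phi\hat\chi/\hat\chi$ is a nonzero constant plus $O(1/k)$. The terms $a_rk^r$ have different orders modulo $n$ and cannot cancel. With the normalization above this gives $a_r=\delta_{r0}+O(1/z)$, so $\Phi\hat\chi$ has the form (2.4).

It follows that $(D^n-z)\Phi\hat\chi=O(k^{n-2})\hat\chi$. The same absence of cancellation shows that all $V_a$ are bounded at infinity, so (1.3) is an oper. The first step of the recursion gives $V_2(\infty)=W_2-(nD+1)\lim_{z\to\infty}za_{n-1}$. Letting $\zeta\to\infty$ we obtain $V_2(\infty)=W_2(\infty)$.

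*Symmetry.* The inverse gauge transformation belongs to the module $\mathcal E$ of the oper, and it is normalized because $a_r=\delta_{r0}+O(1/z)$. So the construction is an involution.

Equation $L\psi=z\psi$ also has a formal solution at $\zeta=\infty$, analogous to (2.4), with coefficients polynomial in $z$. Applying $\Phi$ to it shows that the coefficients $\xi_r$ of the oper, for the dual data, are rational. By symmetry so are those of $L$.

Whenever $L$ is monodromy-free, $\xi_1$ is rational and $W_2$ is bounded at infinity, (2.5) and the indicial equation give
$$D\log\tau=\sum_jd_j\,D\log(1-\zeta/\zeta_j),\qquad W_2(\infty)-W_2(0)=-\kappa\sum_jd_j,\tag{2.19}$$
where the $d_j$ are the multiplicities (1.4). For the dual data the second formula becomes $V_2(\infty)-V_2(0)=-\kappa\sum_j d_j$, now with the multiplicities of the oper. So the total multiplicities agree.

Finally let $\kappa<1-1/n$. Then $\Phi\chi$ equals the decaying solution of the oper times a series in $\lambda$. That series is $1$, since the expansions of the higher coefficients of $\Phi\chi$ contain only the powers $z^{m\kappa-r/n}$. Also $\Phi\psi_i$ is a constant multiple of a Frobenius solution. We have proved the following.

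**Lemma 1.** *The transformation $\Phi$ is a bijection between finite operators and opers with the same momentum. It preserves the total multiplicity of the poles. For $\kappa<1-1/n$ and nonresonant $p$ it preserves the $Q_i$ and the $T_a$.*

## 3 Quantum $\mathfrak{sl}_n$ KdV

From now on $\kappa\in(0,1-1/n)$ is irrational, $q=e^{\mathrm i\pi\kappa}$, and
$$\delta=n-1-n\kappa>0.$$
Let $\alpha_b=\epsilon_b-\epsilon_{b+1}$, $b\in\mathbb Z/n$, be the affine simple roots. The Fock space is generated by modes $a_r(v)$, with $v$ in the span of the roots and $[a_r(v),a_s(v')]=\kappa r(v,v')\delta_{r+s,0}$.

For points $u_j$ with colours $b_j\in\mathbb Z/n$, each colour occurring $m$ times, put $\varrho_r=\sum_j\alpha_{b_j}e^{\mathrm iru_j}$ and
$$\mathcal V=\exp\Big(\sum_{r>0}\frac{a_{-r}(\varrho_r)}r\Big)\exp\Big(-\sum_{r>0}\frac{a_r(\varrho_{-r})}r\Big),$$
$$\Omega=e^{\mathrm i\sum_j(p,\alpha_{b_j})u_j}\prod_{j<j'}|e^{\mathrm iu_j}-e^{\mathrm iu_{j'}}|^{\kappa(\alpha_{b_j},\alpha_{b_{j'}})}\ \mathcal V.$$
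Up to a constant phase, $\Omega$ is the ordered product of screening currents. A finite-dimensional $U_q(\widehat{\mathfrak{sl}}_n)$-module $U$, with lowering operators $F_b$ and weights $h$, gives the transfer matrix
$$\mathbf t_U(\lambda)=\sum_{m\ge0}\lambda^m\sum_{\text{colours}}\ \int_{2\pi>u_1>\dots>u_{nm}>0}\operatorname{Tr}_U\big(x^hF_{b_1}\cdots F_{b_{nm}}\big)\,\Omega\,du.\tag{3.1}$$
These operators preserve the level. They are additive on exact sequences and multiplicative on tensor products ([1, III, §2], [2]). They commute, because the Grothendieck ring is commutative [18]. We restrict them to the finite-dimensional subspace of level $N$.

The symmetric power $S^l$ has the basis $|h\rangle$ with $h_b\ge0$ and $\sum h_b=l$. The action is $F_b|h\rangle=[h_b]\,|h-\alpha_b\rangle$, where $[h]=(q^h-q^{-h})/(q-q^{-1})$. The exterior power $\Lambda^a$ is given by the same formula with $h_b\in\{0,1\}$. Put
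$$\mathbf T_a(\lambda)=\mathbf t_{\Lambda^a}\big((-1)^{a-1}q^{-a}\lambda/c_0\big),\qquad \mathbf S_l(\lambda)=\mathbf t_{S^l}(q^{-l}\lambda/c_0),\qquad c_0=\big(-\mathrm iq^{1/2}\Gamma(1-\kappa)\big)^n.$$
The standard relation between exterior and symmetric powers in the Grothendieck ring [19, 18] reads
$$\sum_{a,l}(-1)^aX^{a+l}\,\mathbf T_a(\lambda)\,\mathbf S_l(\omega^{-a}\lambda)=1.\tag{3.2}$$
The shifts of $\lambda$ can be checked on the linear terms, which are given in Appendix B. The $Q$-operators are the limits of the symmetric powers in which one occupation number becomes infinite, that is, the normalized traces over $q$-oscillators:
$$\mathbf Q_i(\lambda)=\lim_{X\to1/x_i}\ \prod_b(1-Xx_b)\sum_lX^l\,\mathbf S_l(\lambda).\tag{3.3}$$
At each order in $\lambda$ the sum is rational in $X$. By (3.2), the $\mathbf Q_i$ and $\mathbf T_a$ satisfy (2.1).

We will work on lines $p=tp^0$, $t\in\mathbb C$. Choose $p^0$ real, with distinct entries, so that the line meets each hyperplane (2.11) at a general point and $P_0(\eta)=\prod(\eta-p_i^0)$ has distinct critical values. Almost every $p^0$ qualifies. Appendix B proves three properties.

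**(Q1)** The $\mathbf T_a^{(m)}$ are entire in $p$, of exponential type. On every non-real ray in $t$, $\mathbf Q_i^{(m)}=O(|t|^{-m\delta})$.

**(Q2)** If $jm>N$, all $Q$-operators are regular at the general points of $H_{il}^{jm}$.

**(Q3)** Let $\mathcal F_i(p)=\sum_{\sigma\ge0}\gamma_1(p_i+\sigma)$. There are constant matrices $\mathcal N_{ab}$ with $\sum_a\mathcal N_{aa}=N$ and $\sum_{a,b}\mathcal N_{ab}=0$ such that, on non-real rays,
$$\mathbf Q_i^{(1)}=\mathcal F_i+\kappa\sum_{a,b}\mathcal N_{ab}\,\partial_{p_a}\partial_{p_b}\mathcal F_i+O(|t|^{-\delta-3}).\tag{3.4}$$

### 3.1 The governing functions are rational

Substitute the commuting matrices $\mathbf T_a^{(m)}$ into the polynomials of Theorem 1. This gives commuting matrices $w_m$, meromorphic in $p$, for which (2.8) equals $\mathbf Q_i^{(m)}$.

At a general point of any hyperplane (2.11), the coefficients in (2.8) are regular and (2.9) is nonzero. By (Q2) and induction, all the $w$'s are regular there if $jm>N$. Their poles therefore lie on the finitely many hyperplanes with $jm\le N$.

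On our line write $w_m(s)=\sum_bv_{mb}\,t^{n-b}s^b$. Appendix A shows that on non-real rays
$$\text{a monomial of degree }r\text{ in the }v\text{'s enters }Q_i^{(m)}\text{ with coefficient }O(|t|^{nm\kappa+r}).\tag{3.5}$$
By (2.9) and Stirling's formula, the determinant of the rescaled matrix $M$ has exact order $|t|^{(n-1)(nm\kappa+1)}$. Suppose that $v_{lb}=O(|t|^{-1-l(n-1)})$ for $l<m$. Then the nonlinear terms of (2.8) are $O(|t|^{-m\delta})$, and so is the left side by (Q1). Cramer's rule gives $v_{mb}=O(|t|^{-1-m(n-1)})$. Thus
$$[\zeta^m]\,W_a=O\big(|t|^{a-1-m(n-1)}\big),\qquad m\ge1.\tag{3.6}$$
The choice $w_1=-1$ gives $Q_i^{(1)}=\mathcal F_i$. So the same argument applied to (3.4) yields
$$w_1(t\eta)=-1+O(|t|^{-2}).\tag{3.7}$$

As a function of $t$, $w_m$ has finite order, by (Q1), (2.10) and the last paragraph of Appendix A. It has finitely many poles and obeys (3.6) on a dense set of rays. By the Phragmén–Lindelöf principle it is rational in $t$, and (3.6) holds in all directions. After its poles are cleared, $w_m$ is an entire function of $p$ which is a polynomial of bounded degree on almost every line of real direction. Hence $w_m$ is rational in $p$.

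Since $n\ge3$, (2.5) and (3.6) give $[\zeta^m]\tau=O(|t|^{-m})$. The recursion for (2.4) then gives $[\zeta^m](\tau\xi_r)=O(|t|^{nr-m})$. By (2.14), these rational functions have a common denominator which does not depend on $m$. They must therefore vanish for large $m$:
$$\tau\ \text{ and all }\ \tau\xi_r\ \text{ are polynomials in }\zeta.\tag{3.8}$$
In particular the $W_a$ are rational in $\zeta$.

Now pass to a joint eigenvalue. By (3.8), all the $\xi_r$ have poles of bounded order at a zero $\zeta_0$ of $\tau$. Put $k=\mu^{1/n}(\zeta/\zeta_0)^{1/n\kappa}$ in (2.4) and remove the value of the prefactor at $\zeta_0$. The $n$ branches of $\mu^{1/n}$ give $n$ independent Laurent solutions of (2.17) over the field $\mathbb C((\mu^{-1/n}))$. So the singular point is regular, its exponents are distinct integers, and the obstructions to Laurent solutions vanish. These obstructions are polynomials in $\mu$, so they vanish for all $\mu$. Hence $L$ is monodromy-free.

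### 3.2 Behaviour at infinity and the number of poles

On our line, the coefficients and poles of an eigenvalue $L$ lie in a finite extension $E$ of $\mathbb C(t)$. Each place of $E$ defines an absolute value that is trivial on $\mathbb C$. A place is *infinite* if $|t|>1$ and *finite* otherwise. In this subsection, in section 4 and in Appendix C, $|\cdot|$ denotes such an absolute value.

Let $|\sum f_m\zeta^m|_R=\max_m|f_m|R^m$ be the Gauss norm, extended to quotients, and put
$$\|L\|_R=\max\big(1,\ \max_a|W_a|_R^{1/a}\big).$$
Appendix C proves the following lemma for every positive irrational $\kappa$.

**Lemma 2.** *Let $L$ be monodromy-free, with $W_a$ and $\xi_r$ in $E(\zeta)$.*

*(a) At every place, $\log\|L\|_R$ is a convex function of $\log R$.*

*Suppose also that $L+c_1\zeta$ is regular at $\zeta=\infty$ for some $c_1\in E$.*

*(b) $\|L\|_R=\max(1,|t|,(|c_1|R)^{1/n})$. At a finite place every pole $\zeta_0$ has $|c_1\zeta_0|\le1$.*

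*(c) At an infinite place every pole satisfies $c_1\zeta_0\sim t^nP_0(\eta_e)/(1-\kappa)$ for one of the zeros $\eta_e$ of $P_0'$. If $d_e$ is the total multiplicity of the poles attached to $\eta_e$, then*
$$w_1(t\eta)=-c_1\left(1-\frac{\kappa(1-\kappa)}{t^2}\sum_e\frac{d_e}{P_0(\eta_e)}\left[\frac{P_0(\eta)-P_0(\eta_e)}{(\eta-\eta_e)^2}-\frac{\kappa P_0'(\eta)}{\eta-\eta_e}\right]+o(t^{-2})\right).\tag{3.9}$$

For our eigenvalue, $\|L\|_R=1$ at every finite place for all $R<1$. Off the hyperplanes (2.11) this holds because all Taylor coefficients are regular. On a hyperplane, the eigenvalues of the $\mathbf T_a^{(m)}$ are bounded, so the operator $L'$ of subsection 2.1 is regular. Each function $f$ in (2.12) is a regular constant plus the logarithmic derivative of a quotient of series with bounded coefficients. So $|f|_R\le1$, and the bound passes from $L'$ to $L$.

At an infinite place, (3.6) gives $|W_a-W_a(0)|_R\le|t|^{a-1}$ for $R<|t|^{n-1}$. The Gauss norm of a rational function is continuous in $R$. Hence $\|L\|_R=|t|$ for some $R>|t|^{n-1}$.

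Suppose that $s=\max_a(\deg W_a)/a$ is positive. Let $C$ be the leading coefficient of a $W_a$ at which the maximum is attained. By convexity,
$$|C|^{1/a}\le\|L\|_R\,R^{-s}\qquad\text{for all }R.\tag{3.10}$$
Thus $|C|\le1$ at all finite places. If $s\ge1/(n-1)$, then also $|C|<1$ at all infinite places, which is impossible for a nonzero element of $E$. So $s<1/(n-1)$.

It follows that $W_2,\dots,W_{n-1}$ are bounded at $\zeta=\infty$ and $W_n=-c_1\zeta+O(1)$, where $c_1$ is regular at the finite places. By (3.7) and (3.9), $c_1-1$ vanishes at the infinite places. Hence $c_1=1$, and $L$ is finite. Appendix D compares the terms of order $t^{-2}$ in (3.9) and (3.4), and finds $\sum_ed_e=N$.

These conclusions hold for all eigenvalues at all but finitely many points of almost every line. They are constructible conditions on $p$, since by (3.8) the operator $L$ is determined by finitely many rational matrix functions. A Zariski dense constructible set contains a nonempty open set. This proves our second result.

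**Theorem 2.** *For $p$ in a nonempty Zariski open set and off the hyperplanes (2.11), every joint eigenvalue of the $\mathbf T_a$ at level $N$ has a Lax pair (2.2) with finite $L$. Its function $\tau$ is a polynomial of degree $N$.*

## 4 Opers for the excited states

Lemma 1 turns each of these operators into an oper of total multiplicity $N$, whose $Q$-functions are the eigenvalues of the $\mathbf Q_i$. A second oper with the same $Q$-functions would give a finite operator with the same $T_a$. By Theorem 1 and Lemma 1, the two opers coincide.

It remains to show that the singular points are simple. Regard the oper as a finite operator $L^*$ for the dual data (2.18), with Stokes multipliers $T_a^*$ and series $\tau^*$. Exclude the finitely many $\kappa$ for which the discriminant of (2.16), with $\nu=m/\kappa$ and $jm\le N$, vanishes identically. Choose $p^0$ so that the line avoids the zeros of these discriminants. Enlarge $E$ to contain the poles of $L^*$.

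The coefficients of the $T_a^*$ are regular at every finite place. Indeed, they can be computed from $L$. The equation $L\psi=z\psi$ has a solution, formal in $z$, which decays as $\zeta\to+\infty$ and has the formal expansion used in subsection 2.2. The operator $\Phi$ maps it to the decaying solution for $L^*$, and commutes with $\zeta\mapsto e^{2\pi\mathrm i}\zeta$ at fixed $z$. So the two solutions have the same Stokes multipliers.

By Lemma 2(b), the poles of $L$ and its Gauss norm at $R=1$ are bounded by $1$ at a finite place. Hence the coefficients of $L+\zeta$ are jointly holomorphic in the local parameter and in $\zeta$ near $\infty$. The decaying solution and its Stokes multipliers are then holomorphic in the local parameter.

Let $z_0\in E$ be a pole of $L^*$. By Lemma 2(c) for the dual data, $|z_0|=|t|^n$ at every infinite place. So $z_0$ is not constant, and it vanishes at some finite place. There the Taylor coefficients of $L^*$ cannot all be regular. By Theorem 1 the place lies on a hyperplane (2.11) for the dual data, and (2.15) holds for $\tau^*$ with $|\rho|>1$.

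The Newton polygon of (2.15) shows that $\tau^*$ has exactly $jm$ zeros in the open unit disc, all of absolute value $|\rho|^{-1/m}$. In particular $jm\le N$. After multiplication by $\rho^{1/m}$ these zeros reduce to the roots of $\mathcal R(u^m)$, which are distinct. By (2.19), the pole $z_0$ has multiplicity one.

The oper is computed from $L$ by linear algebra of bounded size, so simplicity is again a constructible condition on $p$. We arrive at the main result.

**Theorem 3.** *Let $n\ge3$, $N\ge0$, and let $\kappa\in(0,1-1/n)$ be irrational. There is a nonempty Zariski open set of momenta such that the following holds for every nonresonant $p$ in it.*

*For each joint eigenvector of the transfer matrices at level $N$, there is exactly one oper (1.3) with momentum $p$ whose $Q$-functions are the eigenvalues of $\mathbf Q_1,\dots,\mathbf Q_n$. Its Stokes multipliers are the eigenvalues of the $\mathbf T_a$, and its singular points in $\mathbb C^*$ have total multiplicity $N$.*

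*If $\kappa$ avoids a finite set depending on $N$, the oper has $N$ distinct singular points in $\mathbb C^*$, each with exponents $-1,1,\dots,n-2,n$. It is then a quantum KdV oper in the sense of Feigin and Frenkel.*

## 5 Open problems

Theorem 3 gives a map from states to opers, which is expected to be a bijection. To prove this it would suffice to show that the joint spectrum is generically simple, and that the number of opers with $N$ singular points is at most the number of $(n-1)$-coloured partitions of $N$. The numbers $d_e$ of Lemma 2 should be the sizes of the colours.

We have not treated rational $\kappa$, or the range $1-1/n\le\kappa<1$, where the integrals (3.1) need regularization. The identification of the local integrals of motion with WKB periods of the oper also lies outside our argument.

For other Lie algebras, the determinant (2.10) has an evident analogue as a product over roots. A substitute would be needed for the scalar equation (2.7) and for the explicit kernels of Appendix B.

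## Appendix A: proof of (2.9) and (3.5)

*The determinant.* Put $\nu=m\kappa$ and $\theta=v\,d/dv$. The series $h_i(v)=\sum_\sigma\gamma_m(p_i+\sigma)v^{p_i+\sigma}$ solve the hypergeometric equation $[P(\theta)-vP(\theta+\nu)]h=0$. Abel's formula gives
$$\det(\theta^bh_i)_{0\le b<n}=\pm\prod_i\gamma_m(p_i)\prod_{i<l}p_{il}\cdot(1-v)^{-n\nu}.$$
At $v=1$ this equation has $n-1$ holomorphic solutions and one with exponent $n-1-n\nu$. Since $\gamma_m(s)\sim s^{n\nu-n}$, all the $h_i$ have the same singular part, $\Gamma(n\nu-n+1)(1-v)^{n-1-n\nu}(1+\dots)$.

The holomorphic part of $\theta^bh_i$ takes the value $M_{ib}$ at $v=1$, for $b\le n-2$. To see this, subtract from the summand finitely many multiples of $\Gamma(\sigma+\mu)/\sigma!$ with $\mu\notin\mathbb Z$, until the series converges. Both regularizations give zero on the subtracted terms. Comparing the coefficients of $(1-v)^{-n\nu}$ proves (2.9).

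*The estimate.* Fix a large constant $C$. Say that $f(s,t)$ has *order* $\mu$ if, for every $J$,
$$f=s^\mu\Big(\sum_{r<J}s^{-r}f_r(t/s)+O(|s|^{-J})\Big),\qquad \operatorname{Re}s\ge C|t|,\quad |t|\ge1,\tag{A1}$$
with the $f_r$ holomorphic in a fixed disc of radius greater than $1/C$. Orders add under multiplication and are preserved by bounded shifts of $s$.

For $\mu\notin\mathbb Z$, regularized summation raises the order by one. Indeed, $s^\mu f_0(t/s)$ has an antiderivative $s^{\mu+1}\tilde f_0(t/s)$, obtained by dividing the $j$-th Taylor coefficient by $\mu+1-j$. One applies the Euler–Maclaurin formula to each term of (A1) and sums the remainder absolutely.

By Stirling's formula, $t^{n-b}(s+l\kappa)^b\gamma_l(s)$ has order $nl\kappa$. By (2.7), the coefficient in $g^{(m)}$ of a monomial of degree $r$ therefore has order $nm\kappa+r$. This gives the bound (3.5) at $s=p_i+\sigma$ when $\sigma$ is a large multiple of $|t|$.

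To reach all smaller $\sigma\ge0$, iterate (2.7). On a non-real ray the numbers $\sigma+p_{ij}$, $j\ne i$, have size $|t|$ and stay in a sector away from the negative axis. So in this range
$$|t^{n-b}(s+l\kappa)^b\gamma_l(s)|\le C'|t|^{\,n+(n-1)(l\kappa-1)}(1+\sigma)^{l\kappa-1}.$$
The sum of these bounds over unit steps is $O(|t|^{nl\kappa+1})$. Induction on $r$ proves (3.5), uniformly for $p^0$ in a small complex neighbourhood.

For arbitrary $\arg t$, the same iteration bounds the coefficients of $Q_i^{(m)}$ by a power of $|t|$, outside small discs around finitely many arithmetic progressions. Solving (2.1) for the $T_a^{(m)}$ and using the maximum principle shows that their coefficients are entire functions of $t$ of finite order.

## Appendix B: proof of properties (Q1)–(Q3)

*An integral formula.* Let $u^b$ be the set of $m$ points of colour $b$. Reading a word in (3.1) in increasing order of $u$, a particle arrives at site $b$ at the times $u^{b-1}$ and departs at the times $u^b$. Let $c_b(u)$ be the number of arrivals minus the number of departures strictly before $u$, and put
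$$\ell_b=\sum u^b-\sum u^{b-1}=\int_0^{2\pi}c_b(u)\,du,\qquad f_b(Y)=\sum_{h\ge0}Y^h\prod_{u\in u^b}\big(1-\omega^{-h-c_b(u)}\big).$$
The function $f_b$ is rational, with simple poles at $Y=1,\omega,\dots,\omega^m$, and $(1-Y)f_b\to1$ as $Y\to1$. We use the identities
$$[h]=\frac{q^h(1-\omega^{-h})}{q-q^{-1}},\qquad \sum_{u\in u^b}c_b(u)=\frac m2+\frac12\sum_{u\in u^b,\,v\in u^{b-1}}\operatorname{sgn}(u-v),$$
$$|1-e^{\mathrm i\ell}|^{-\kappa}q^{\frac12\operatorname{sgn}\ell}=(1-e^{\mathrm i\ell})^{-\kappa}e^{\mathrm i\kappa\ell/2}\qquad(|\ell|<2\pi).\tag{B1}$$
Together with $\sum_b\ell_b=0$, they turn (3.3) into
$$\mathbf Q_i^{(m)}=\frac1{m!^n}\Big(\frac{\Gamma(\kappa)}{2\pi}\Big)^{nm}\int_{[0,2\pi]^{nm}}\mathcal V\prod_b|\Delta_b|^{2\kappa}K_b\ du,\tag{B2}$$
$$K_b=e^{\mathrm ip_{bi}\ell_b}(1-Y_b)f_b(Y_b)\prod_{u\in u^b,\,v\in u^{b-1}}\big(1-e^{\mathrm i(u-v)}\big)^{-\kappa},\qquad Y_b=x_b/x_i.$$
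Here $\Delta_b$ is the Vandermonde determinant of the $e^{\mathrm iu}$, $u\in u^b$. For $b=i$ the factor $(1-Y_b)f_b(Y_b)$ is $1$.

A term of $f_b$ vanishes if $h+c_b$ becomes negative, since there is then a departure from height zero. So moving a point from $2\pi$ to $0$ only shifts the index $h$, and the resulting power of $Y_b$ cancels the change in $e^{\mathrm ip_{bi}\ell_b}$. Thus $K_b$ is invariant under a common rotation of its arguments on the circle.

*Proof of (Q1).* By Cauchy's determinant formula, the modulus of the product of Coulomb factors is
$$\prod_b\Big|\det\big((e^{\mathrm iu}-e^{\mathrm iv})^{-1}\big)_{u\in u^b,\,v\in u^{b-1}}\Big|^\kappa.$$
Since $\kappa<1$, this is bounded by a finite sum of products $G_1\cdots G_n$. Here $G_b$ is the product of $|e^{\mathrm iu}-e^{\mathrm iv}|^{-\kappa}$ over a matching of $u^b$ with $u^{b-1}$.

Hölder's inequality reduces the integral to the $n$ integrals of $\prod_{b\ne b_0}G_b^{n/(n-1)}$. In these the singularities have exponent $\kappa'=n\kappa/(n-1)<1$ and form open chains. This proves absolute convergence, and with it the statement about $\mathbf T_a^{(m)}$.

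On a non-real ray, $|\operatorname{Im}p_{bi}|$ has order $|t|$ for $b\ne i$. If $|Y_b|<1$, the terms of $e^{\mathrm ip_{bi}\ell_b}f_b$ are bounded by constants times $\exp(-|\operatorname{Im}p_{bi}|\int(h+c_b))$, where $h+c_b\ge0$. If $|Y_b|>1$, expand $f_b$ as minus the sum over $h<0$. Its nonzero terms have $h+1+c_b\le0$, and after multiplication by $1-Y_b$ they obey the same bound with $|h+1+c_b|$.

The level sets of these step functions consist of arcs that match arrivals with departures. So the integrand gains a factor $\exp(-\epsilon|t|\sum\operatorname{dist})$, summed over a second matching for each $b\ne i$. These matchings divide the points into $m$ groups with one point of each colour. By the triangle inequality we may, at the cost of decreasing $\epsilon$, take the exponential factors on the links $b\ne b_0$ instead.

Now integrate the colours one at a time from the end of the chain. Each variable occurs in one exponential factor and one singular factor, and contributes $O(|t|^{\kappa'-1})$. The total is $O(|t|^{m(n-1)(\kappa'-1)})=O(|t|^{-m\delta})$.

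*Proof of (Q2).* At a general point of $H_{il}^{jm}$, the only vanishing denominator in the recursion (2.1) is that of $\mathbf Q_i^{(m)}$. So it suffices to show that the residue of (B2) at $Y_l=\omega^m$ vanishes.

The residue of $f_l$ is proportional to $\prod_{u\in u^l}\omega^{-c_l(u)}$. By (B1), this replaces $K_l$ by a constant times
$$e^{-\mathrm ij\ell_l}\prod_{u\in u^l,\,v\in u^{l-1}}\big(1-e^{\mathrm i(v-u)}\big)^{-\kappa}.$$
Rotate all points of the colours $i,i+1,\dots,l-1$ by an angle $\phi$. The integral does not change. In the integrand, only $K_i$, the new $K_l$ and $\mathcal V$ depend on $\phi$. Their frequencies in $\phi$ are at least $0$, $jm$ and $-N$ respectively. The last bound holds because the annihilation operators act on level $N$. For $jm>N$ the average over $\phi$ is therefore zero.

*Proof of (Q3).* For $m=1$ and $b\ne i$, $K_b$ is the periodic function of $\ell=\ell_b$ which on $(0,2\pi)$ equals
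$$\frac{1-\omega^{-1}}{1-Y_b\omega^{-1}}\,e^{\mathrm ip_{bi}\ell}(1-e^{\mathrm i\ell})^{-\kappa}.$$
By the beta integral, its $\sigma$-th Fourier coefficient is $\Gamma(\sigma+p_{ib}+\kappa)/(\Gamma(\kappa)\Gamma(\sigma+p_{ib}+1))$. The same formula holds for $b=i$. So (B2) with $\mathcal V=1$ equals $\mathcal F_i$.

The level $N$ block of $\mathcal V$ is a trigonometric polynomial in $\ell=(\ell_1,\dots,\ell_n)$, with Taylor expansion
$$1-\sum_{r>0}a_{-r}(\ell)a_r(\ell)+O(\ell^3).$$
Multiplying the integrand by $e^{\mathrm i(v,\ell)}$, $v\in\mathbb Z^n$, replaces $\mathcal F_i(p)$ by $\mathcal F_i(p+v)$. By Appendix A and Cauchy's estimates, the third derivatives of $\mathcal F_i$ are $O(|t|^{-\delta-3})$. Taylor's formula gives (3.4) with $\mathcal N_{ab}=\kappa^{-1}\sum_{r>0}a_{-r}(\bar\epsilon_a)a_r(\bar\epsilon_b)$, where $\bar\epsilon_a$ is the projection of $\epsilon_a$ to the span of the roots.

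*The linear terms of (3.2).* For $m=1$, let $J$ be the set of sites at which the departure precedes the arrival, and $x_J=\prod_{b\in J}x_b$. The trace over $\Lambda^a$ is $x_J\delta_{a,|J|}$. The generating function of the traces over the $S^l$ is $X^{|J|}x_J/(B^{(0)}(qX)B^{(0)}(X/q))$. These two contributions cancel in (3.2).

## Appendix C: proof of Lemma 2

Extend the absolute value to a complete algebraically closed field. Its residue field is $\mathbb C$, and a bar denotes reduction.

*Norms.* Since $L\psi=0$ has only meromorphic solutions at $\zeta\ne0$, the module $\mathcal E$ at $z=0$ has a basis on which each power $D^s$ acts by a polynomial matrix $N_s$. Consider the Gauss norm of any disc, and let $|D|$ be the operator norm of $D$ on rational functions. The Christol–Dwork theorem and the formula for the spectral radius [20, Theorem 6.5.3 and Lemma 6.2.5] give
$$\max\big(|D|,\ \max_a|W_a|^{1/a}\big)=\max\big(|D|,\ \limsup_s|N_s|^{1/s}\big).\tag{C1}$$
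For discs centred at $0$ we have $|D|=1$, and the logarithm of the right side is convex in $\log R$. This proves (a).

The slopes of $\log\|L\|_R$ have denominators at most $n$. Under the additional hypothesis they lie in $[0,1/n]$, so they equal $0$ or $1/n$. Matching the behaviour at $R\to0$ and $R\to\infty$ gives the formula in (b).

Let $\zeta_0$ be a pole and $R=|\zeta_0|$. Choose $\Lambda$ with $|\Lambda|=\|L\|_R$. Let $Z_a$ be the sum of the principal parts of $W_a$ in the disc $|\zeta-\zeta_0|<R$. Then $|Z_a|_R\le|\Lambda|^a$.

If $|\Lambda|>1$, this inequality is strict. Otherwise the reduction of $W_a/\Lambda^a$ would have a pole at $\zeta/\zeta_0=1$, and the left side of (C1) would exceed $|\Lambda|$ on a slightly smaller disc about $\zeta_0$. The right side cannot do so, by the maximum principle.

The function $W_a-W_a(0)+\delta_{an}c_1\zeta$ is the sum of the functions $Z_a-Z_a(0)$ over all such discs. At radius $R'$ each of them has norm at most $|Z_a|_R\min(1,R'/R)$. By the formula in (b), their sum has norm strictly less than $\|L\|_{R'}^a$ whenever $\|L\|_{R'}>1$.

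*Position of the poles.* Suppose that $|\Lambda|>1$. Put $\zeta=\zeta_0e^{-\kappa y}$, so that $D=\partial_y$. We have just shown that the symbol of $\Lambda^{-n}L$, with $\eta=D/\Lambda$, reduces to
$$\bar P(\eta)-\bar c\,e^{-\kappa y},\qquad \bar P(\eta)=\prod_i\big(\eta-\overline{p_i/\Lambda}\big),\qquad \bar c=\overline{c_1\zeta_0/\Lambda^n}.$$
Choose $\varepsilon$ with $|\varepsilon|=\max_a|Z_a/\Lambda^a|_R<1$. Let $\Pi(y,\eta)$ be the reduction of $\varepsilon^{-1}\sum_aZ_a\Lambda^{-a}\eta^{n-a}$. It has a pole at $y=0$ and degree at most $n-2$ in $\eta$.

The series $U=\Lambda^{-1}D\log\hat\chi$ solves
$$\sum_a\Lambda^{-a}W_a\,(\Lambda^{-1}D+U)^{n-a}\,1=(k/\Lambda)^n,\qquad W_0=1,\quad W_1=0.$$
Its coefficients in powers of $\Lambda/k$ are thus polynomials in $\Lambda^{-1}$ and the derivatives of the $W_a/\Lambda^a$. At $\Lambda^{-1}=0$ they are those of the algebraic root. Since the $\xi_r$ are rational, each term of $U\,dy$, with $k=k_0e^{-y/n}$, has zero residues.

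Subtract the same expression formed from $W_a-Z_a$, which has no poles in the disc. Divide by $\varepsilon$, sum the residues in the disc, and reduce. Only the terms linear in the $Z_a$ and free of $\Lambda^{-1}$ survive. We obtain
$$\operatorname*{Res}_{y=0}\frac{\Pi(y,\eta)}{\bar P'(\eta)}\,dy=0\tag{C2}$$
along the general level curve of $e^y(\bar P(\eta)-\bar ce^{-\kappa y})$. On these curves $\bar P'(\eta)\,d/dy$ is the vector field
$$\mathcal X=\bar P'(\eta)\,\partial_y-\big(\bar P(\eta)-(1-\kappa)\bar ce^{-\kappa y}\big)\partial_\eta.$$
Removing the highest pole repeatedly, we find $G=\sum_{b=1}^JG_b(\eta)y^{-b}$, with rational $G_b$, such that $\Pi-\mathcal XG$ has at most a simple pole in $y$. By (C2) it has none. In particular $G\neq0$, and we take $G_J\ne0$.

The top coefficient of $\Pi$ is $-J\bar P'G_J$, and it has degree at most $n-2$. So $G_J$ vanishes at infinity and has a pole at some zero $\eta_0$ of $\bar P'$. We claim that every pole $\eta_0$ of $G_J$ satisfies
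$$\bar P'(\eta_0)=0,\qquad \bar P(\eta_0)=(1-\kappa)\bar c.\tag{C3}$$
For $1\le b\le J$, the coefficient of $y^{-b}$ in $\mathcal XG$ is a polynomial in $\eta$. It equals
$$-(b-1)\bar P'G_{b-1}-\big(\bar P-(1-\kappa)\bar c\big)G_b'+\sum_{b'>b}\mathrm{const}\cdot G'_{b'}.$$
If the second equation of (C3) failed, the pole orders of $G_J,\dots,G_1$ at $\eta_0$ would increase strictly. Nothing could then cancel the pole of $G_1'$ in the case $b=1$. This proves (C3).

If $|c_1\zeta_0|>\max(1,|t|^n)$, then $\bar P=\eta^n$ and $\bar c\ne0$, which contradicts (C3). This completes (b). At an infinite place we may therefore take $\Lambda=t$ and $\bar P=P_0$. Since $P_0$ has simple roots, (C3) gives the first statement of (c).

*The principal parts.* At an infinite place $\eta_0=\eta_e$ is unique and is a simple zero of $P_0'$. So $G_J$ is a multiple of $1/(\eta-\eta_e)$, and the top coefficient of $\Pi$ has degree exactly $n-2$. Its leading term comes from $Z_2$.

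By (2.5) and (2.19), $Z_2$ has norm $1$, and its reduction has principal part $d_e(-ny^{-2}+y^{-1})$. Hence we can take $\varepsilon=t^{-2}$, and then $J=1$ and $G=d_e/(y(\eta-\eta_e))$. The principal part of $\Pi$ is
$$d_e\left(-\frac{P_0'(\eta)}{(\eta-\eta_e)\,y^2}+\frac{P_0(\eta)-P_0(\eta_e)}{(\eta-\eta_e)^2\,y}\right).$$
Among rational functions of $u=\zeta/\zeta_0$ that vanish at $0$ and have their only pole at $u=1$, the principal parts $y^{-1}$ and $y^{-2}$ belong to $\kappa u/(1-u)$ and $\kappa^2u/(1-u)^2$. Taking the coefficient of $\zeta$ and summing over $e$ gives (3.9).

## Appendix D: proof that the number of poles equals the level

Let $t\to\infty$ along a non-real ray. For a rational function $f$ with finite poles only at the $p_a^0$, put
$$I_i[f]=\int_{p_i^0}^{\infty}f(\eta)\,P_0(\eta)^{\kappa-1}\,d\eta.$$
The path is $\eta=p_i^0+\sigma/t$, $\sigma>0$, and finite parts are taken at both ends. All exponents are non-integer, so $I_i$ vanishes on total derivatives and commutes with differentiation in $p^0$.

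For polynomial $f$, the proof in Appendix A gives, locally uniformly in $p^0$,
$${\sum_{\sigma\ge0}}'f\Big(\frac{p_i+\sigma}t\Big)\gamma_1(p_i+\sigma)=t^{-\delta}\big(I_i[f]+o(1)\big).\tag{D1}$$
The range $\sigma\le C|t|$ contributes a Riemann sum, and the tail contributes the leading term of (A1). By (2.9) and (D1), the vectors $I[\eta^b]$, $0\le b\le n-2$, are linearly independent.

Using the derivatives of $\eta^{b+1}P_0^{\kappa-1}$, every polynomial can be reduced to a combination of the $1/(\eta-p_a^0)$. So $I$ has rank at least $n-1$ on the span of these $n$ functions. Its kernel there is thus spanned by $P_0'/P_0$.

Now insert (3.9), with $c_1=1$, into (2.8). Use the derivative of
$$P_0^{\kappa-1}\,\frac{P_0(\eta)-P_0(\eta_e)}{P_0(\eta_e)\,(\eta-\eta_e)}$$
to replace the $e$-th bracket, divided by $P_0(\eta_e)$, by $(1-\kappa)P_0'/(P_0\cdot(\eta-\eta_e))$. This gives
$$t^{\delta+2}\big(Q_i^{(1)}-\mathcal F_i\big)\longrightarrow-\kappa(1-\kappa)^2\,I_i\Big[\frac{P_0'}{P_0}\sum_e\frac{d_e}{\eta-\eta_e}\Big].\tag{D2}$$

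On the other hand, evaluate (3.4) on unit eigenvectors. Along a subsequence the diagonal matrix elements of the $\mathcal N_{ab}$ converge to numbers $n_{ab}$ with $\sum n_{aa}=N$ and $\sum n_{ab}=0$. Differentiate (D1) twice in $p^0$ for $f=1$, and use the derivatives of $P_0^{\kappa-1}/(\eta-p_a^0)$. The same limit is then $\kappa(1-\kappa)^2I_i[A]$, where
$$A=\sum_{a,b}\frac{n_{ab}}{(\eta-p_a^0)(\eta-p_b^0)}-\frac{P_0'}{P_0}\sum_a\frac{n_{aa}}{\eta-p_a^0}.$$

So the function $A+(P_0'/P_0)\sum_ed_e/(\eta-\eta_e)$ lies in the kernel of $I$. It has only simple poles, at the $p_a^0$, and at infinity it equals
$$n\Big(\sum_ed_e-N\Big)\eta^{-2}+O(\eta^{-3}).$$
It must be a multiple of $P_0'/P_0\sim n/\eta$, and is therefore zero. Hence $\sum_ed_e=N$.
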